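\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title[Vector-valued single annulus estimates]{Vector-valued single annulus estimates for directional Hilbert transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
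We prove a vector-valued Lacey--Li theorem: along any measurable planar vector field, the Hilbert transforms restricted to dyadic frequency annuli act boundedly on $L^p(\ell^q)$ for $2<q\le p<\infty$. The range is exact, and we obtain the sharp bound $\sqrt{\log N}$ for the square function over $N$ annuli. These estimates are extrapolated from a new weighted form of the scalar theorem.
\end{abstract}

\keywords{directional Hilbert transform, measurable vector fields, vector-valued inequalities, weighted inequalities, extrapolation, time-frequency analysis}
\subjclass[2020]{Primary: 42B20; Secondary: 42B25, 46E30}

\maketitle

\section{Introduction}

Singular integrals along variable directions combine the geometry of Kakeya sets with the analysis behind Carleson's theorem. The basic example is
\[
 H_vf(z):=\frac1\pi\operatorname{p.v.}\int_\RR f(z-\tau v(z))\frac{\dd\tau}{\tau},\qquad z\in\RR^2,
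\]
where $v\colon\RR^2\to S^1$ is measurable. In general $H_v$ is unbounded on every $L^p$, but this changes when the frequency is confined to one annulus. Fix $\psi\in C_c^\infty(\RR^2\setminus\{0\})$ with $\psi(\zeta)=1$ for $1\le|\zeta|\le\frac32$ (a normalisation needed only for lower bounds), and let $P_k:=\psi(2^{-k}D)$. Lacey and Li \cite{LL06} proved that $H_vP_k$ is of weak type $(2,2)$ and bounded on $L^p$ for $2<p<\infty$, uniformly in $v$ and $k$.

To treat many annuli at once, one needs a vector-valued version of this theorem. Finding one for measurable $v$ is problem (vii) in the recent survey of Di Plinio and Parissis \cite{DP26}. We solve this problem for the spaces $L^p(\ell^q)$.

\begin{thm}\label{thm:main}
Let $p,q\in(1,\infty)$. The estimate
\begin{equation}\label{eq:main}
 \Big\|\Big(\sum_{k\in\ZZ}|H_vP_kf_k|^q\Big)^{1/q}\Big\|_{p}\le C\Big\|\Big(\sum_{k\in\ZZ}|f_k|^q\Big)^{1/q}\Big\|_{p}
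\end{equation}
holds with $C$ independent of the measurable field $v$ if and only if $2<q\le p$. In this range one can take $C=C_p(q-2)^{-1/2}$, and the order of this constant as $q\downarrow2$ is optimal.
\end{thm}

The case $q=p$ is the Lacey--Li theorem. The main new content is the estimate for $q<p$. It has the following consequence for square functions.

\begin{cor}\label{cor:square}
Let $p\in(2,\infty)$, let $v$ be measurable and let $f\in L^p(\RR^2)$. Then
\[
 \Big\|\Big(\sum_{k\in\ZZ}|H_vP_kf|^q\Big)^{1/q}\Big\|_{p}\lesssim_{p,q}\|f\|_p,\qquad 2<q<\infty,
\]
and for every set $\mc K$ of $N\ge2$ integers
\[
 \Big\|\Big(\sum_{k\in\mc K}|H_vP_kf|^2\Big)^{1/2}\Big\|_{p}\lesssim_p\sqrt{\log N}\,\|f\|_p .
\]
The factor $\sqrt{\log N}$ is optimal.
\end{cor}

For comparison, the scalar theorem gives the first estimate only for $q\ge p$, and the second with the factor $N^{1/2-1/p}$. The earlier results that go further place restrictions on either the field or the operator. Bateman and Thiele \cite{BT13}, building on \cite{Bat13}, proved square function estimates for fields that depend on one variable. Di Plinio, Guo, Thiele and Zorin-Kranich \cite[Theorem \emph{on single scale operators}]{DGTZ18} allowed measurable fields and all $p>2$, with the kernel $1/\tau$ replaced by a Schwartz function. For Lipschitz fields, bounds for the truncated operator are the subject of Stein's conjecture \cite{LL10}, whose $L^2$ form is proved in the preprint \cite{OAI26}. None of these results is used below.

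We obtain Theorem \ref{thm:main} from a scalar weighted inequality, which is easiest to state in terms of slopes. For measurable $u\colon\RR^2\to\RR$ let $H_u$ be the Hilbert transform along $(1,u)$. Fix a real $\Phi\in C_c^\infty(-1,1)$ with integral zero, and let $Q_k$ be convolution with $2^k\Phi(2^k\cdot)$ in the second variable. In Section \ref{sec:prel} we define a maximal operator $\mc M_u$ which, on each parallelogram, only counts the points where the field is aligned with that parallelogram. It is bounded on $L^p$ for all $p>1$, uniformly in $u$. Put $\mc M_{u,r}w:=(\mc M_u(w^r))^{1/r}$.

\begin{thm}\label{thm:weighted}
Let $r>1$ and $2<q\le q_0<\infty$. For all measurable $u$, all measurable $w\ge0$, all $k\in\ZZ$ and all Schwartz functions $f$,
\begin{align}
 \sup_{\lambda>0}\lambda^2\int_{\{|H_uQ_kf|>\lambda\}}w&\le C_r\int|f|^2\,\mc M_{u,r}w,\label{eq:wweak}\\
 \int|H_uQ_kf|^q\,w&\le\frac{C_{r,q_0}}{q-2}\int|f|^q\,\mc M_{u,r}w.\label{eq:wstrong}
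\end{align}
\end{thm}

Inequalities of this form go back to \cite{FS71,CF76}, and Beltran \cite{Bel18} proved one for the Carleson operator. The essential feature here is that the weight on the right does not depend on $k$. Duality in the $q$-concavification of the underlying space, as in Rubio de Francia extrapolation \cite{RdF84,ALV19}, then gives vector-valued estimates (Section \ref{sec:extrap}).

The core of the proof is a localised single annulus estimate (Section \ref{sec:local}), from which Theorem \ref{thm:weighted} is derived in Section \ref{sec:weights}. We follow the density, size and tree scheme of Lacey and Thiele \cite{LT00}, adapted to the plane in \cite{LL06,Bat13}. The new point is to encode the support of $f$ in a variable truncation of the kernel, which suppresses dense tiles already at the exponent $2$. Section \ref{sec:sharp} contains the examples that show optimality.

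\subsection*{Notation}
Points are written $z=(x,y)$ and frequencies $\zeta=(\xi,\eta)$. We put $e(\tau):=\exp(2\pi i\tau)$ and $\hat f(\zeta):=\int f(z)e(-z\cdot\zeta)\dd z$. The Hardy--Littlewood maximal operator, in one or two variables, is denoted by $M$. Implicit constants may depend on the fixed auxiliary functions, but never on the vector field.

\section{Preliminaries}\label{sec:prel}

\subsection{A maximal operator adapted to the field}
A \emph{parallelogram} is an open set
\[
 R=R(z_0,a,\ell,h):=\{(x,y):|x-x_0|<\ell,\ |y-y_0-a(x-x_0)|<h\}.
\]
We write $a_R,\ell_R,h_R$ for its parameters, and $3R$ for $R(z_0,a,3\ell,3h)$. Given a measurable $u\colon\RR^2\to\RR$, define
\[
 V(R):=\Big\{z\in R:|u(z)-a_R|<\frac{h_R}{\ell_R}\Big\},\qquad
 \mc M_uw(z):=\sup_{R\ni z}\frac1{|R|}\int_{V(R)}|w|.
\]
The next proof is a covering argument in the style of C\'ordoba and R.~Fefferman \cite{CF75}. Related coverings appear in \cite{LL10,BT13,DGTZ18}.

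\begin{prop}\label{prop:max}
For $1<p\le\infty$ we have $\|\mc M_uw\|_p\lesssim_p\|w\|_p$, uniformly in $u$.
\end{prop}

\begin{proof}
Let $|G|<\infty$, and let $\mc R$ be a finite family of parallelograms with $|G\cap V(R)|>\delta|R|$. Go through $\mc R$ in order of decreasing $\ell_R$. Let $\mc P(R)$ consist of the previously selected $R'$ with $V(R')\cap V(R)\ne\emptyset$, and select $R$ if
\begin{equation}\label{eq:select}
 H(R):=\sum_{R'\in\mc P(R)}h_{R'}\le h_R .
\end{equation}
Let $\mc R'$ be the selected family.

Suppose that $R$ is rejected, $(x,y)\in R$ and $R'\in\mc P(R)$. Then $R$ meets $R'$, $\ell_{R'}\ge\ell_R$ and $|a_R-a_{R'}|\le(h_R+h_{R'})/\ell_R$. Hence the vertical section of $3R'$ over $x$ is an interval of length $6h_{R'}$ whose centre is within $4h_R+3h_{R'}$ of $y$. All these sections lie within $10H(R)$ of $y$, and their total length is $6H(R)$. So the vertical maximal function of $\sum_{R'\in\mc R'}\ind_{3R'}$ is at least $\frac3{10}$ on $R$. The weak type $(1,1)$ inequality gives
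\[
 \Big|\bigcup_{R\in\mc R}R\Big|\lesssim\sum_{R\in\mc R'}|R|=:A.
\]

Put $\nu:=\sum_{R\in\mc R'}\ind_{V(R)}$. If $R_1,\dots,R_n$ were selected in this order and the sets $V(R_i)$ have a common point, then $R_i\in\mc P(R_{i+1})$ for $i<n$, and $|\bigcap_iV(R_i)|\le4h_{R_1}\ell_{R_n}$. Summing successively over $R_1,\dots,R_{n-1}$ with \eqref{eq:select}, we get $\int\binom{\nu}{n}\le A$ for every $n\geq 1$. Thus $\int\nu^n\lesssim_nA$, and
\[
 \delta A\le\int_G\nu\lesssim_n|G|^{1/n'}A^{1/n},\qquad n\ge2.
\]
It follows that $|\{\mc M_u\ind_G>\delta\}|\lesssim_n\delta^{-n'}|G|$. Since $n'\to1$ and the $L^\infty$ bound is trivial, interpolation completes the proof.
\end{proof}

\subsection{Truncations}
Fix a real even $\vartheta\in C_c^\infty(-1,1)$ which equals $1$ near the origin. For $a\in\RR$ and $L>0$ let
\[
 H_a^Lf(x,y):=\frac1\pi\int_\RR f(x-\tau,y-a\tau)\big(1-\vartheta(\tau/L)\big)\frac{\dd\tau}{\tau}.
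\]
This operator has multiplier $m(L(\xi+a\eta))$, where $m$ is the Fourier transform of $(1-\vartheta(\tau))/\pi\tau$. The function $m$ is odd, $m+i\sgn$ is smooth, and all derivatives of $m$ decay rapidly at infinity. In particular $m|_{(0,\infty)}$ extends smoothly to $[0,\infty)$, and we use this extension when $L=0$.

\section{A localised single annulus estimate}\label{sec:local}

Fix a real $\gamma\in C_c^\infty(1,2)$ such that $\sum_{h\in2^{\ZZ/2}}\gamma(h\eta)^2=1$ for $\eta>0$.

\begin{thm}\label{thm:local}
Let $E\subset\RR^2$ have finite measure, let $u\colon\RR^2\to\RR$ and $L\colon E\to(0,\infty)$ be measurable, and let $\delta>0$. For $z\in E$ put $\Sigma(z):=\{z+\tau(1,u(z)):|\tau|\le L(z)\}$. Suppose that
\begin{equation}\label{eq:hyp}
 |E\cap V(R)|\le\delta|R|\quad\text{whenever $h_R\ge1$ and $R\supset\Sigma(z)$ for some $z\in E$.}
\end{equation}
Then for $2\le q<\infty$ and $f\in L^2\cap L^\infty$,
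\begin{equation}\label{eq:local}
 \int_E\big|H_{u(z)}^{L(z)}\gamma(D_y)^2f(z)\big|\dd z\lesssim_q\delta^{1/q}|E|^{1-1/q}\|f\|_2^{2/q}\|f\|_\infty^{1-2/q}.
\end{equation}
\end{thm}

The integrand is defined at every point, since $m(L(\xi+a\eta))\gamma(\eta)^2$ is square integrable. We first pass to a discrete model and then prove four lemmas.

\subsection{Discretisation}
For $\eta>0$ put $\theta:=-\xi/\eta$, so that $\xi+a\eta=\eta(a-\theta)$. The reflection $x\mapsto-x$ preserves the form of \eqref{eq:hyp} and interchanges the regions $\theta<a$ and $\theta>a$. It therefore suffices to treat the part of the multiplier where $\theta<a$.

Choose a real $\rho\in C_c^\infty(-\frac14,\frac14)$ with $\sum_{n\in\ZZ}\rho(\cdot-\frac n4)^2=1$, and define $\varphi$ by $\hat\varphi(\zeta):=\rho(\theta)\gamma(\eta)$. A \emph{tile} $s$ consists of a dyadic interval $I_s$ with length $\ell_s$ and centre $x_s$, a slope $a_s\in(4\ell_s)^{-1}\ZZ$, and a height $y_s\in a_sx_s+\ZZ$. Put $z_s:=(x_s,y_s)$ and
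\[
 A_sz:=\Big(\frac{x-x_s}{\ell_s},\,y-y_s-a_s(x-x_s)\Big),\qquad
 \chi_s(z):=\frac1{1+|A_sz|^2}.
\]
Let $\varphi_s:=\ell_s^{-1/2}\varphi\circ A_s$ and $c_s:=\langle f,\varphi_s\rangle$. Then
\[
 \hat\varphi_s(\zeta)=\ell_s^{1/2}e(-z_s\cdot\zeta)\rho(\ell_s(\theta-a_s))\gamma(\eta).
\]
As $\hat\varphi$ is supported in $(-\frac12,\frac12)\times(1,2)$, expansion in Fourier series gives
\begin{equation}\label{eq:frame}
 \sum_{s:\,\ell_s=\ell}c_s\varphi_s=\gamma(D_y)^2f,\qquad\ell\in2^\ZZ,
\end{equation}
and the $\varphi_s$ of one scale satisfy Bessel's inequality with a uniform constant.

Take $\kappa\in C_c^\infty(8,32)$ with $\sum_{\ell\in2^\ZZ}\kappa(\ell\tau)=1$ for $\tau>0$. For $a\in\RR$ and $L\ge0$ define $\Psi_s^{a,L}$ by
\[
 \widehat{\Psi_s^{a,L}}(\zeta):=m(L\eta(a-\theta))\,\kappa(\ell_s(a-\theta))\,\hat\varphi_s(\zeta),
\]
and put $\Psi_s(z):=\Psi_s^{u(z),L(z)}(z)$ for $z\in E$. The Schwartz function $\ell_s^{1/2}\Psi_s^{a,L}\circ A_s^{-1}$ depends only on $\alpha=\ell_s(a-a_s)$ and $L/\ell_s$. It is smooth in these parameters, decays rapidly in the second, and vanishes unless $7<\alpha<33$. Hence, for every $n$,
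\begin{align}
 |\Psi_s^{a,L}|&\lesssim_n\ell_s^{-1/2}\chi_s^n\,(1+L/\ell_s)^{-n}\,\ind_{(7,33)}(\ell_s(a-a_s)),\label{eq:decay}\\
 |\Psi_s^{a,L}-\Psi_s^{b,0}|&\lesssim_n\ell_s^{-1/2}\chi_s^n\,\big(\ell_s|a-b|+L/\ell_s\big).\label{eq:diff}
\end{align}
By \eqref{eq:frame} and dominated convergence, the function to be estimated is a pointwise iterated limit of finite partial sums of $\sum_sc_s\Psi_s$. By Fatou's lemma it is enough to bound
\[
 \int_E\Big|\sum_{s\in\mc S}c_s\Psi_s\Big|
\]
by the right-hand side of \eqref{eq:local}, for every finite set of tiles $\mc S$.

Let $B:=128$. The interval $a_s+\ell_s^{-1}[-1,33]$ is shorter than $B/(3\ell_s)$. It is therefore contained in an interval $\omega_s$ of length $B/\ell_s$ from one of the two dyadic grids $\{2^j([0,1)+n+(-1)^j\iota):j,n\in\ZZ\}$, $\iota\in\{0,\frac13\}$. After splitting $\mc S$ into twenty parts, we may assume that all $\omega_s$ belong to one grid $\mc D$, and that distinct scales $\ell_s$ differ by a factor of at least $8B$. Note that $\Psi_s(z)=0$ unless $u(z)\in\omega_s$.

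\subsection{Trees, density and size}
A \emph{top} $t$ consists of a dyadic interval $I_t$, with centre $x_t$, and an affine function $\Gamma_t\colon\RR\to\RR$, with slope $b_t$. Let $\omega_t\in\mc D$ be the interval of length $B/|I_t|$ that contains $b_t$, and put
\[
 \chi_t(z):=\big(1+|I_t|^{-2}(x-x_t)^2+(y-\Gamma_t(x))^2\big)^{-1}.
\]
We write $s\prec t$ if $I_s\subset I_t$, $b_t\in\omega_s$ and $|y_s-\Gamma_t(x_s)|\le1$. In that case $\omega_t\subset\omega_s$ and
\begin{equation}\label{eq:chi}
 \chi_s(z)\simeq\big(1+\ell_s^{-2}(x-x_s)^2+(y-\Gamma_t(x))^2\big)^{-1}\lesssim\chi_t(z).
\end{equation}
A \emph{tree} with top $t$ is a set $\mc T\subset\mc S$ of tiles $s\prec t$, and its \emph{length} is $|I_t|$. Only boundedly many tiles of a tree share the same interval $I_s$. The tree is \emph{lacunary} if $\ell_s(b_t-a_s)\ge2$ for all $s\in\mc T$. In a lacunary tree,
\begin{equation}\label{eq:lac}
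 \ell_s^{-1}\le\xi+b_t\eta\le4B\ell_s^{-1}\quad\text{on the support of $\hat\varphi_s$}.
\end{equation}

For $K\in\{1,2,4,\dots\}$ let
\[
 E(t,K):=\{z\in E:u(z)\in\omega_t,\ |x-x_t|\le K|I_t|,\ |y-\Gamma_t(x)|\le K\}.
\]
For a tile $s$ and a set $\mc S'\subset\mc S$, define
\[
 \dens(s):=\sup_{t\succ s}\sup_K\frac{|E(t,K)|}{K^4|I_t|},\qquad
 \size(\mc S'):=\sup\Big(\frac1{|I_t|}\sum_{s\in\mc T}|c_s|^2\Big)^{1/2},
\]
where the last supremum is over lacunary trees $\mc T\subset\mc S'$ with top $t$. Summation over $K$ gives
\begin{equation}\label{eq:dens}
 \int_{E\cap u^{-1}(\omega_t)}\chi_t^3\lesssim\dens(s)|I_t|,\qquad s\prec t.
\end{equation}
Each tile is a lacunary tree with top interval $I_s$ and slope $a_s+2/\ell_s$, so
\begin{equation}\label{eq:single}
 |c_s|\le\size(\mc S')\ell_s^{1/2},\qquad s\in\mc S'.
\end{equation}

\begin{lem}\label{lem:bessel}
Let $\mc T$ be a lacunary tree with top $t$, and let $g$ be either $\sum_{s\in\mc T}c_s\varphi_s$ or $\sum_{s\in\mc T}c_s\Psi_s^{b_t,0}$. Then for every integer $n\ge0$,
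\[
 \|\chi_t^{-n}g\|_2^2\lesssim_n\sum_{s\in\mc T}|c_s|^2.
\]
Moreover $\size(\mc S)\lesssim\|f\|_\infty$.
\end{lem}

\begin{proof}
Multiplication by the polynomial $\chi_t^{-n}$ does not enlarge Fourier supports, so by \eqref{eq:lac} different scales are orthogonal. Within one scale, the term of $\chi_t^{-n}g$ indexed by $s$ is $O(|c_s|\ell_s^{-1/2}\chi_s^2)$ by \eqref{eq:chi}, and $\sum_s\chi_s^2\lesssim1$. Cauchy--Schwarz gives the first claim. For the second, take $g=\sum_{\mc T}c_s\varphi_s$ and use
\[
 \sum_{s\in\mc T}|c_s|^2=\langle g,f\rangle\le\|\chi_t^{-1}g\|_2\|\chi_tf\|_2\lesssim\|\chi_t^{-1}g\|_2\,|I_t|^{1/2}\|f\|_\infty.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:dens}
For $\beta>0$, the set $\{s\in\mc S:\dens(s)>\beta\}$ is a union of trees of total length $O(|E|/\beta)$.
\end{lem}

\begin{proof}
For each such $s$ choose $t(s)\succ s$ and $K(s)$ with $|E(t(s),K(s))|>\beta K(s)^4|I_{t(s)}|$. Fix $K$, and go through the tops $t(s)$ with $K(s)=K$ in order of decreasing length. Keep $t$ if $E(t,K)$ is disjoint from the corresponding sets of the tops already kept. The kept tops have total length at most $\beta^{-1}K^{-4}|E|$.

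If $K(s)=K$, then $E(t(s),K)$ meets $E(t,K)$ for a kept $t$ with $|I_t|\ge|I_{t(s)}|$. It follows that $b_t\in\omega_t\subset\omega_{t(s)}\subset\omega_s$ and $I_s\subset5KI_t$. Comparing $\Gamma_t$ and $\Gamma_{t(s)}$ at a common point of the two sets, we also get $|y_s-\Gamma_t(x_s)|\lesssim K$. All tiles associated with $t$ are thus covered by $O(K^2)$ trees, whose tops are obtained by translating $I_t$ and adding integers to $\Gamma_t$. Now sum over $K$.
\end{proof}

\begin{lem}\label{lem:size}
Suppose that $\mc S'\subset\mc S$ and $\size(\mc S')\le2\sigma$. Then $\mc S'$ is the union of a set of size at most $\sigma$ and of trees of total length $O(\sigma^{-2}\|f\|_2^2)$.
\end{lem}

\begin{proof}
Let $\eps:=\min_{s\in\mc S}\ell_s^{-1}$. At step $i$, consider the lacunary trees $\mc T$ of remaining tiles with $\sum_{\mc T}|c_s|^2>\sigma^2|I_t|$. Choose one, $\mc T_i$ with top $t_i=(I_i,\Gamma_i)$, whose slope $b_i$ is within $\eps$ of the infimum of the available slopes. Remove all tiles with
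\begin{equation}\label{eq:remove}
 I_s\subset I_i,\qquad b_i\in\omega_s,\qquad|y_s-\Gamma_i(x_s)|\le2B.
\end{equation}
These form $O(1)$ trees of length $|I_i|$. When the process stops, the remaining set has size at most $\sigma$. Put
\[
 g_i:=\sum_{s\in\mc T_i}c_s\varphi_s,\qquad A:=\sum_i\sum_{s\in\mc T_i}|c_s|^2\simeq\sigma^2\sum_i|I_i|.
\]
Since $A=\langle\sum_ig_i,f\rangle$, it suffices to prove that $\|\sum_ig_i\|_2^2\lesssim A$.

Expand the square. Pairs of tiles of equal scale contribute $O(A)$ by Bessel's inequality. Let $\mc B_i$ be the set of $s'\in\bigcup_j\mc T_j$ with $\ell_{s'}\le|I_i|$ and $|b_i-a_{s'}|\le1/(2\ell_{s'})$. If $s\in\mc T_i$, $\ell_{s'}<\ell_s$ and $\langle\varphi_s,\varphi_{s'}\rangle\ne0$, then
\[
 |b_i-a_{s'}|\le\frac{B+1/4}{\ell_s}+\frac1{4\ell_{s'}}\le\frac1{2\ell_{s'}},
\]
so $s'\in\mc B_i$. Conversely, if $s\in\mc T_i$, $s'\in\mc B_i$ and $\ell_s\le\ell_{s'}$, then $\varphi_s\perp\varphi_{s'}$ by lacunarity. The pairs of unequal scales therefore contribute exactly
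\begin{equation}\label{eq:off}
 2\operatorname{Re}\sum_i\sum_{s'\in\mc B_i}\overline{c_{s'}}\langle g_i,\varphi_{s'}\rangle .
\end{equation}

Fix $i$. We claim that the sets
\[
 \Pi_{s'}:=\{z:x\in I_{s'},\ |y-y_{s'}-b_i(x-x_{s'})|\le1\},\qquad s'\in\mc B_i,
\]
have bounded overlap. This is clear within one scale. Suppose that $\Pi_{s'}$ meets $\Pi_{s''}$, where $s'\in\mc T_j$, $s''\in\mc T_k$ and $\ell_{s'}<\ell_{s''}$. Then $|b_k-b_i|\le(B+1)/\ell_{s''}\le1/(4\ell_{s'})$, whence $|b_k-a_{s'}|\le3/(4\ell_{s'})$. So $b_k\in\omega_{s'}$ and $b_j-b_k\ge5/(4\ell_{s'})>\eps$, which forces $k<j$. Furthermore $I_{s'}\subset I_{s''}\subset I_k$ and
\[
 |y_{s'}-\Gamma_k(x_{s'})|\le2+|b_i-b_k|\ell_{s''}+1\le2B.
\]
By \eqref{eq:remove}, $s'$ was removed no later than step $k$. This contradicts $s'\in\mc T_j$ and proves the claim.

Let $M_S$ be the strong maximal operator in the coordinates $(x,y-\Gamma_i(x))$. For $s'\in\mc B_i$, $z'\in\Pi_{s'}$ and all $z$, we have $\chi_{t_i}(z)\chi_{s'}(z)\lesssim\chi_{t_i}(z')$, because $\ell_{s'}\le|I_i|$ and $\ell_{s'}|b_i-a_{s'}|\le\frac12$. By \eqref{eq:single},
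\[
 |c_{s'}\langle g_i,\varphi_{s'}\rangle|\lesssim\sigma\int|g_i|\chi_{s'}^3\lesssim\sigma\ell_{s'}\chi_{t_i}(z')\,M_S(\chi_{t_i}^{-1}g_i)(z').
\]
Average over $z'\in\Pi_{s'}$, sum over $s'$, and apply the claim and Lemma \ref{lem:bessel}. The inner sum in \eqref{eq:off} is then bounded by a multiple of
\[
 \sigma\|\chi_{t_i}\|_2\|\chi_{t_i}^{-1}g_i\|_2\lesssim\sigma^2|I_i|.\qedhere
\]
\end{proof}

\subsection{The tree estimate}
Hypothesis \eqref{eq:hyp} is used only in the next lemma, where it replaces the usual factor $\beta$ by $\min(\beta,\delta)$.

\begin{lem}\label{lem:tree}
Let $\mc T$ be a tree with top $t$. Suppose that $\size(\mc T)\le\sigma$ and that $\beta/2<\dens(s)\le\beta$ for all $s\in\mc T$. Then
\[
 \int_E\Big|\sum_{s\in\mc T}c_s\Psi_s\Big|\lesssim\sigma\min(\beta,\delta)|I_t|.
\]
\end{lem}

\begin{proof}
Write $t=(I,\Gamma)$, $b=b_t$, $Y=y-\Gamma(x)$ and $D:=\max(1,\beta/\delta)$. By splitting $\mc T$ according to its maximal intervals $I_s$, we may assume that $I=I_{s^*}$ for some $s^*\in\mc T$.

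\textbf{Step 1:} the gain from \eqref{eq:hyp}. We show that for some absolute $c_0>0$,
\begin{equation}\label{eq:gain}
 \chi_t(z)^{-1}+(L(z)/\ell_s)^2\ge c_0D\qquad\text{if }z\in E,\ s\in\mc T,\ u(z)\in\omega_s .
\end{equation}
Put $\Lambda:=\chi_t(z)^{-1/2}+L(z)/\ell_s\ge1$. Since $|u(z)-b|\le B/\ell_s$, the segment $\Sigma(z)$ lies in the region $|x-x_t|\le\Lambda|I|$, $|Y|\le B\Lambda$. Choose $t^*\succ s^*$ and $K$ with $|E(t^*,K)|>\frac\beta2K^4|I_{t^*}|$. Both $\Gamma$ and $\Gamma_{t^*}$ are within $1$ of $y_{s^*}$ at $x_t$, and both have slope in $\omega_{s^*}$. So $|\Gamma-\Gamma_{t^*}|\le2+B\Lambda$ on that region. Consequently
\[
 R:=R\big((x_{t^*},\Gamma_{t^*}(x_{t^*})),\,b_{t^*},\,2\Lambda K|I_{t^*}|,\,4B\Lambda K\big)
\]
contains $\Sigma(z)$, and $V(R)\supset E(t^*,K)$. Now \eqref{eq:hyp} gives $\frac\beta2K^4\le32B\delta\Lambda^2K^2$, which implies \eqref{eq:gain}.

\textbf{Step 2:} small tiles. Let $\mc J$ be the partition of $\RR$ into the maximal dyadic intervals $J$ such that $3J$ contains no $I_s$, $s\in\mc T$. The triple of the parent of $J\in\mc J$ contains some $I_s$. Hence the intervals with $|J|\le|I|$ lie in $13I$, and there are $O(1)$ intervals of each greater length. For $x\in J$ we split the sum according to whether $\ell_s\le2|J|$ or $\ell_s\ge4|J|$.

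By \eqref{eq:decay}, \eqref{eq:chi}, \eqref{eq:single} and \eqref{eq:gain},
\[
 |c_s\Psi_s(z)|\lesssim\sigma D^{-1}\chi_s(z)^5\ind_{\omega_s}(u(z)),\qquad z\in E.
\]
If $\ell_s<|J|$, then $\dist(I_s,J)\ge|J|$. Applying \eqref{eq:dens} with the top $(I_s,\Gamma)$, we bound the contribution of the tiles with $\ell_s\le2|J|$ by a multiple of
\begin{align*}
 \frac{\sigma\beta}D\sum_{J\in\mc J}\ \sum_{\ell_s\le2|J|}\ell_s\Big(1+\frac{\dist(I_s,J)}{\ell_s}\Big)^{-4}
 &\lesssim\frac{\sigma\beta}D\sum_{J\in\mc J}\ \sum_{\substack{\ell\in2^\ZZ\\ \ell\le\min(2|J|,|I|)}}\frac{\ell^4}{|J|^3}
 \lesssim\frac{\sigma\beta}D|I|.
\end{align*}

\textbf{Step 3:} large tiles. These occur only if $4|J|\le|I|$. For such $J$, choose $s_0\in\mc T$ with $I_{s_0}$ inside the triple of the parent of $J$. Let $t_J:=(I',\Gamma)$, where $I'\supset I_{s_0}$ is dyadic of length $4|J|$. Then $s_0\prec t_J$, and $\omega_s\subset\omega_{t_J}$ whenever $s\in\mc T$ and $\ell_s\ge4|J|$. On $J\times\RR$ we have $\chi_t\simeq\chi_{t_J}\simeq(1+Y^2)^{-1}$. Put
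\[
 g:=\sum_{s\in\mc T}c_s\Psi_s^{b,0},\qquad g^*(x):=\sup_{Y\in\RR}(1+Y^2)^4|g(x,\Gamma(x)+Y)|.
\]
By \eqref{eq:decay}, the tiles that contribute to $g$ form a lacunary tree. The function $Y\mapsto(1+Y^2)^4g(x,\Gamma(x)+Y)$ has spectrum in $[1,2]$, so its supremum is controlled by its $L^2$ norm. Lemma \ref{lem:bessel} therefore gives $\|g^*\|_{L^2(\RR)}\lesssim\sigma|I|^{1/2}$. We claim that for $z\in E\cap(J\times\RR)$,
\begin{equation}\label{eq:large}
 \Big|\sum_{\ell_s\ge4|J|}c_s\Psi_s(z)\Big|\lesssim\frac{\ind_{\omega_{t_J}}(u(z))}{D(1+Y^2)^3}\Big(\sigma+\inf_JMg^*\Big).
\end{equation}

The left-hand side vanishes unless $u(z)\in\omega_{t_J}$. If $\chi_t(z)^{-1}<c_0D/2$, then by \eqref{eq:gain} every nonzero term has $(L(z)/\ell_s)^2\ge c_0D/2$. In this case \eqref{eq:large} follows from \eqref{eq:decay} by summing a geometric series.

Otherwise $(1+Y^2)^{-1}\lesssim D^{-1}$, and it suffices to prove \eqref{eq:large} with denominator $(1+Y^2)^4$. Abbreviate $L=L(z)$ and $d=|u(z)-b|$. By \eqref{eq:decay} and \eqref{eq:diff},
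\[
 \big|\Psi_s(z)-\ind_{\{L<\ell_s<1/d\}}\Psi_s^{b,0}(z)\big|\lesssim\ell_s^{-1/2}\chi_s(z)^5\Big(\min\Big(\frac L{\ell_s},\frac{\ell_s}L\Big)+\ell_sd\,\ind_{\{\ell_sd\le B\}}\Big).
\]
The last factor has a bounded sum over all scales, so these errors contribute $O(\sigma(1+Y^2)^{-4})$. What remains is a difference of at most two sums $\sum_{\ell_s\ge\lambda}c_s\Psi_s^{b,0}(z)$, where $\lambda\ge4|J|$ is a scale of $\mc T$. By \eqref{eq:lac}, such a sum is obtained from $g$ by applying the multiplier $\phi(\lambda(\xi+b\eta))$, where $\phi\in C_c^\infty(-8B,8B)$ is a fixed function equal to $1$ on $[-4B,4B]$. This is a convolution in the direction $(1,b)$ with a Schwartz function at scale $\lambda$. The sum is therefore $O((1+Y^2)^{-4}\inf_JMg^*)$, and \eqref{eq:large} follows.

Integrate \eqref{eq:large} using \eqref{eq:dens} for $s_0\prec t_J$, and sum over $J$. The result is at most a multiple of
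\[
 \frac\beta D\int_{13I}(\sigma+Mg^*)\lesssim\frac{\sigma\beta}D|I|.
\]
Since $\beta/D=\min(\beta,\delta)$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Tiles of density zero have $\Psi_s=0$ almost everywhere on $E$ and can be discarded, as can tiles with $c_s=0$. For $\beta\in2^\ZZ$ consider the tiles with $\beta/2<\dens(s)\le\beta$. By Lemmas \ref{lem:bessel} and \ref{lem:size}, they split into sets $\mc S_{\beta,\sigma}$ of size at most $2\sigma$, indexed by dyadic $\sigma\lesssim\|f\|_\infty$, each of which is a union of trees of total length $O(\sigma^{-2}\|f\|_2^2)$. By Lemma \ref{lem:dens}, each is also a union of trees of total length $O(|E|/\beta)$. Subsets of trees are trees, so in both cases the unions can be taken disjoint. Lemma \ref{lem:tree} gives
\[
 \int_E\Big|\sum_{s\in\mc S}c_s\Psi_s\Big|\lesssim\sum_\beta\min(\beta,\delta)\sum_{\sigma\lesssim\|f\|_\infty}\sigma\min\Big(\frac{|E|}\beta,\frac{\|f\|_2^2}{\sigma^2}\Big).
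\]
The inner sum is $\lesssim_q(|E|/\beta)^{1-1/q}\|f\|_2^{2/q}\|f\|_\infty^{1-2/q}$. For $q=2$ this follows by splitting it into two geometric series, and for $q>2$ by bounding the minimum by a geometric mean. Finally $\sum_\beta\min(\beta,\delta)\beta^{1/q-1}\lesssim_q\delta^{1/q}$.
\end{proof}

\section{Weighted estimates}\label{sec:weights}

For $\eps>0$ put $T_\eps f(z):=H^\eps_{u(z)}Q_0f(z)$, that is,
\[
 T_\eps f(z)=\frac1\pi\iint f(x-\tau,y-u(z)\tau-y')\Phi(y')\frac{1-\vartheta(\tau/\eps)}\tau\dd y'\dd\tau .
\]
For each $z$ this is a bounded functional on $L^q$, $1\le q<\infty$. All estimates below are uniform in $\eps$. Localising to a pair of sets, as in the next lemma, is also the route to vector-valued estimates in \cite{BT13}.

\begin{lem}\label{lem:twosets}
Let $F,G\subset\RR^2$ be measurable, and suppose that $\mc M_u\ind_G\le\delta$ on $F$. Then
\[
 \|\ind_GT_\eps(\ind_Ff)\|_{L^{2,\infty}}\lesssim\delta^{1/2}\|f\|_2,\qquad
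 \|\ind_GT_\eps(\ind_Ff)\|_q\lesssim_q\delta^{1/q}\|f\|_q\quad(2<q<\infty).
\]
\end{lem}

\begin{proof}
Let $f\in L^2\cap L^\infty$ be real and vanish outside $F$. Define the measurable function
\[
 L(z):=\sup\big(\{\eps\}\cup\{\lambda>0:|F\cap R(z,u(z),\lambda,1)|=0\}\big).
\]
If $L(z)=\infty$, then $T_\eps f(z)=0$. Otherwise $T_\eps f(z)=H^{L(z)}_{u(z)}Q_0f(z)$, since the two kernels agree almost everywhere on $F$.

Let $E\subset G\cap\{L<\infty\}$ have finite measure, and suppose that $R\supset\Sigma(z)$ for some $z\in E$. Let $R'$ be obtained from $R$ by replacing $h_R$ with $h_R+1$. As $R$ is open, $R'$ contains $R(z,u(z),\lambda,1)$ for some $\lambda>L(z)$, and so $R'$ meets $F$. Since $V(R)\subset V(R')$, we obtain
\begin{equation}\label{eq:allheights}
 |E\cap V(R)|\le\delta|R'|=\delta(1+h_R^{-1})|R|.
\end{equation}

Choose $\tilde\gamma\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$, and put $f_h:=\tilde\gamma(hD_y)Q_0f$. Because $\hat\Phi$ is a Schwartz function with $\hat\Phi(0)=0$, the kernel of $\tilde\gamma(hD_y)Q_0$ has $L^1(\RR)$ norm $O(\min(h,h^{-1}))$. As $f$ and the kernels of $H_a^L$ and $Q_0$ are real,
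\[
 T_\eps f(z)=2\operatorname{Re}\sum_{h\in2^{\ZZ/2}}H^{L(z)}_{u(z)}\gamma(hD_y)^2f_h(z),\qquad z\in E.
\]
After a dilation in $y$, Theorem \ref{thm:local} applies to $\gamma(hD_y)$ with the condition $h_R\ge h$ in \eqref{eq:hyp}. By \eqref{eq:allheights}, this condition holds with constant $\delta(1+h^{-1})$. Since $\sum_h\min(h,h^{-1})(1+h^{-1})^{1/2}<\infty$, we conclude that
\[
 \int_E|T_\eps f|\lesssim_q\delta^{1/q}|E|^{1-1/q}\|f\|_2^{2/q}\|f\|_\infty^{1-2/q},\qquad2\le q<\infty.
\]
For $q=2$ this gives the first assertion. For $q>2$ it says that $\ind_GT_\eps\ind_F$ has restricted weak type $(q,q)$ with constant $O_q(\delta^{1/q})$. Interpolation between the exponents $2$ and $2q$ gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
By dilation we may take $k=0$, and by monotone convergence we may assume that $w$ is bounded and not almost everywhere zero. Then $W:=\mc M_{u,r}w$ is bounded and everywhere positive. Let $f\in L^2\cap L^\infty$, and put
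\[
 G_n:=\{2^n<w\le2^{n+1}\},\qquad F_j:=\{2^j<W\le2^{j+1}\},\qquad n,j\in\ZZ.
\]
On $F_j$ we have $\mc M_u\ind_{G_n}\le\min(1,2^{r(j+1-n)})$. Let $X_q$ denote $L^q$ if $q>2$, and $L^{2,\infty}$ with an equivalent norm if $q=2$. By Lemma \ref{lem:twosets} and the triangle inequality,
\[
 2^{n/q}\|\ind_{G_n}T_\eps f\|_{X_q}\lesssim_{q,r}\sum_j\min\big(2^{(n-j)/q},2^{(r-1)(j-n)/q}\big)\,2^{j/q}\|\ind_{F_j}f\|_q .
\]
The minimum is summable in $n-j$ because $r>1$. Young's inequality on $\ZZ$ yields
\[
 \sum_n2^n\|\ind_{G_n}T_\eps f\|_{X_q}^q\lesssim_{q,r}\int|f|^q\,W.
\]
Thus $T_\eps$ maps $L^2(W)$ to $L^{2,\infty}(w)$ and $L^{2q_0}(W)$ to $L^{2q_0}(w)$. The Marcinkiewicz theorem bounds the $q$-th power of its norm from $L^q(W)$ to $L^q(w)$ by
\[
 C_{r,q_0}\Big(\frac1{q-2}+\frac1{2q_0-q}\Big)\lesssim_{q_0}\frac{C_{r,q_0}}{q-2},\qquad2<q\le q_0.
\]
For Schwartz $f$ we have $T_\eps f\to H_uQ_0f$ pointwise as $\eps\to0$, and Fatou's lemma finishes the proof.
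\end{proof}

\section{Extrapolation}\label{sec:extrap}

We first return from slopes to unit vector fields and annuli.

\begin{prop}\label{prop:annuli}
Let $v\colon\RR^2\to S^1$ be measurable and let $r>1$. There is an operator $\mc N$ on nonnegative functions, independent of $k$, such that \eqref{eq:wweak} and \eqref{eq:wstrong} hold with $H_vP_k$ in place of $H_uQ_k$ and $\mc N$ in place of $\mc M_{u,r}$. Moreover $\|\mc Nw\|_a\lesssim_{r,a_0}\|w\|_a$ whenever $r<a_0\le a\le\infty$.
\end{prop}

\begin{proof}
On the set where $|v_2|\le|v_1|$ we have $H_v=\pm H_u$ with $u:=v_2/v_1\in[-1,1]$. Extend $u$ by zero. Write $\psi=\psi_0+\psi_1$, with $\psi_0\in C_c^\infty(\{|\xi|>|\eta|\})$ and $\psi_1\in C_c^\infty(\{\eta\ne0\})$. Let $\Phi$ be the derivative of a nonnegative bump function with support so small that $\hat\Phi(\eta)\ne0$ on the support of $\psi_1$. Then
\[
 H_uP_k=\tilde\psi_0(2^{-k}D)+H_uQ_k\tilde\psi_1(2^{-k}D),
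\]
where $\tilde\psi_0:=-i\sgn(\xi)\psi_0$ and $\tilde\psi_1:=\psi_1/\hat\Phi(\eta)$ belong to $C_c^\infty(\RR^2)$. By H\"older's inequality, $\int|\tilde\psi_i(2^{-k}D)f|^qw\le C^q\int|f|^qMw$. Theorem \ref{thm:weighted} therefore gives both estimates on this set, with the weight $M(w+\mc M_{u,r}w)$ on the right. On the complementary set, interchange the coordinates. Let $\mc Nw$ be the sum of the two resulting weights. Its bounds follow from Proposition \ref{prop:max}.
\end{proof}

If $Y$ is a $q$-convex Banach function space with the Fatou property, then its concavification $Y^q$, normed by $\|g\|_{Y^q}:=\||g|^{1/q}\|_Y^q$, is a Banach function space and is normed by its associate space $(Y^q)'$. See \cite{ALV19} for this terminology, and for the use of weights in $(Y^q)'$ to obtain vector-valued estimates.

\begin{cor}\label{cor:extrap}
Let $2<q\le q_0$, let $Y$ be such a space over $\RR^2$, and suppose that $\mc N$ is bounded on $(Y^q)'$ with norm $A$. Then for all finite sequences of Schwartz functions,
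\[
 \Big\|\Big(\sum_k|H_vP_kf_k|^q\Big)^{1/q}\Big\|_Y\le\Big(\frac{C_{r,q_0}A}{q-2}\Big)^{1/q}\Big\|\Big(\sum_k|f_k|^q\Big)^{1/q}\Big\|_Y .
\]
\end{cor}

\begin{proof}
For $w\ge0$ in the unit ball of $(Y^q)'$, Proposition \ref{prop:annuli} gives
\[
 \int\sum_k|H_vP_kf_k|^q\,w\le\frac{C_{r,q_0}}{q-2}\int\sum_k|f_k|^q\,\mc Nw\le\frac{C_{r,q_0}A}{q-2}\Big\|\sum_k|f_k|^q\Big\|_{Y^q}.
\]
Take the supremum over $w$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:main} and Corollary \ref{cor:square}]
Let $2<q\le p$. Take $Y=L^p$, $q_0=p$ and $1<r<(p/2)'$, with $r$ depending only on $p$. Then $(Y^q)'=L^{(p/q)'}$ and $(p/q)'\ge(p/2)'$, so $A\lesssim_p1$. Since $(q-2)^{-1/q}\lesssim_p(q-2)^{-1/2}$, Corollary \ref{cor:extrap} gives \eqref{eq:main} with the stated constant. General $f_k\in L^p$ are reached by density, as $f\mapsto H_vP_kf(z)$ is continuous on $L^p$ for each $z$.

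Now take $f_k:=\tilde P_kf$, where $\tilde P_k$ is a smooth Littlewood--Paley projection with $P_k\tilde P_k=P_k$. By the Littlewood--Paley inequality, the norm on the right of \eqref{eq:main} is $O_p(\|f\|_p)$. This proves the first estimate of Corollary \ref{cor:square} for $q\le p$, and hence for all $q>2$. For the second, use $\|\cdot\|_{\ell^2(\mc K)}\le N^{1/2-1/q}\|\cdot\|_{\ell^q(\mc K)}$ with $q=\min(p,2+1/\log N)$.
\end{proof}

\begin{rmk}
The same argument with \eqref{eq:wweak} gives an endpoint estimate at $q=2$. For $2\le p<\infty$,
\[
 \sup_{\lambda>0}\Big\|\lambda\big(\#\{k:|H_vP_kf_k|>\lambda\}\big)^{1/2}\Big\|_p\lesssim_p\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p .
\]
\end{rmk}

\section{Optimality}\label{sec:sharp}

The next construction starts from a periodic form of the radial example that rules out a strong $L^2$ bound on one annulus (see \cite{LL06}). It places nearly independent copies of this example on different annuli. Karagulyan \cite{Kar07} used a related superposition of widely separated frequencies for maximal directional Hilbert transforms.

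\begin{prop}\label{prop:lower}
Let $1<p<\infty$. For every large $N$ there are a measurable field $v$, integers $k_1<\dots<k_N$ and a bounded, compactly supported $f$ with $\|f\|_p\lesssim_p\sqrt N$ such that
\[
 \Big(\sum_{n=1}^N|H_vP_{k_n}f|^2\Big)^{1/2}\gtrsim\sqrt{N\log N}
\]
on a set of measure at least $\frac12$.
\end{prop}

\begin{proof}
\textbf{Step 1:} one annulus. Let $K:=\lfloor(\sqrt N/10)^{1/3}\rfloor$ and $X:=10K^2$. On $\TT^2$ put
\[
 g(x,y):=(KX)^{-1/2}\sum_{4K<\eta\le5K}\ \sum_{\substack{\xi\text{ odd}\\|\xi|<X}}e(\xi x+\eta y),\qquad
 \Delta(y):=\sum_{4K<\eta\le5K}e(\eta y).
\]
For $a\in U:=\{0,2,\dots,2K\}$, let $H_a$ act on $g$ through its multiplier $-i\sgn(\xi+a\eta)$. Summing the geometric series in $\xi$ gives
\[
 (KX)^{1/2}H_ag(x,y)=\frac{\Delta(y-ax)-\cos(2\pi Xx)\Delta(y)}{\sin2\pi x}.
\]
On the region $8K^{-2}\le x\le(8K)^{-1}$, $Kx\le y\le2Kx$, choose $\upsilon(x,y)\in U$ measurably with $|y-\upsilon x|\le x$. Elsewhere put $\upsilon=0$. On this region $|\Delta(y-\upsilon x)|\ge2K/\pi$ and $|\Delta(y)|\le K/16$. So $\tilde g(z):=H_{\upsilon(z)}g(z)$ satisfies
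\[
 A:=\|\tilde g\|_{L^2(\TT^2)}^2\gtrsim\frac1{K^3}\int_{8K^{-2}}^{(8K)^{-1}}\frac{K^2}{x^2}\,Kx\dd x\gtrsim\log N.
\]
Also $g$ has mean zero, $\|g\|_2=1$, and $|g|,|\tilde g|\le(KX)^{1/2}\le N^{1/4}$.

\textbf{Step 2:} iteration. Fix $\eps>0$ small in terms of $K$, and let $\lambda_n:=2^{k_n}/(4K)$, with $k_n$ to be chosen. On $S:=[0,1]^2$ define $u_0:=0$ and, recursively,
\[
 Z_n(z):=\lambda_n\big(\eps^nx,\ y-u_{n-1}(z)x\big)\in\TT^2,\qquad u_n:=u_{n-1}+\eps^n\upsilon\circ Z_n.
\]
Put $f_n:=\ind_S\,g\circ Z_n$ and $f:=\sum_{n=1}^Nf_n$. Let $u:=u_N$, extended by zero, and let $v$ be the unit field in the direction $(1,u)$. The function $u_n$ takes values in the finite set $U_n:=\eps U+\dots+\eps^nU$, which does not depend on the $k_j$.

The function $f_n$ is a finite linear combination of the functions
\[
 \ind_{S\cap\{u_{n-1}=a\}}(z)\,e(\lambda_n\zeta_a\cdot z),\qquad\zeta_a:=(\eps^n\xi-a\eta,\eta),
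\]
where $a\in U_{n-1}$ and $(\xi,\eta)$ is a frequency of $g$. For small $\eps$ we have $\psi(\zeta_a/4K)=1$. For $b\in U_N$, the number $\zeta_a\cdot(1,b)=\eps^n\xi+(b-a)\eta$ is nonzero. Indeed, if the first $n-1$ digits of $b$ differ from those of $a$, then $|b-a|\ge\eps^{n-1}$ and the second term dominates. If they agree and $b_n\in U$ is the next digit, then this number has the sign of the odd integer $\xi+b_n\eta$.

If $\mu$ is a bounded multiplier that is continuous at $\zeta_0$ and $|F|<\infty$, then by Plancherel's theorem
\[
 \big\|\big(\mu(D/\lambda)-\mu(\zeta_0)\big)\big[\ind_F\,e(\lambda\zeta_0\cdot)\big]\big\|_2\to0,\qquad\lambda\to\infty.
\]
Apply this to $H_bP_{k_n}$ for each of the finitely many $b\in U_N$. With $k_1,\dots,k_{n-1}$ fixed, it follows that $H_uP_{k_n}f_n-\tilde g\circ Z_n\to0$ in $L^2(S)$ as $k_n\to\infty$, uniformly in the later choices. In the same limit $P_{k_j}f_n$ and $P_{k_n}f_j$ tend to zero in $L^2$ for $j<n$, and $\|H_u\|_{L^2\to L^2}\le\#U_N$. So if $k_1,k_2,\dots$ are chosen successively large enough, then
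\begin{equation}\label{eq:approx}
 \sum_{n=1}^N\|H_vP_{k_n}f-\tilde g\circ Z_n\|_{L^2(S)}^2\le1.
\end{equation}

\textbf{Step 3:} independence. For bounded measurable $F$ on $S$ and $G$ on $\TT^2$, we have $\int_SF\cdot(G\circ Z_n)\to\int_SF\int_{\TT^2}G$ as $k_n\to\infty$. This follows from the Riemann--Lebesgue lemma on each set $\{u_{n-1}=a\}$. We can therefore also arrange that any prescribed finite collection of integrals $\int_S\prod_nG_n\circ Z_n$ is arbitrarily close to its value for independent, uniformly distributed $Z_n$. Fix an even integer $p_1\ge\max(p,4)$. Rosenthal's inequality and a variance computation then give
\[
 \int_S|f|^{p_1}\lesssim_{p_1}N^{p_1/2}+N^{1+p_1/4}\lesssim N^{p_1/2},\qquad
 \int_S\Big(\sum_n|\tilde g\circ Z_n|^2-NA\Big)^2\le2N^{3/2}A.
\]
The first estimate bounds $\|f\|_p$. By the second, $\sum_n|\tilde g\circ Z_n|^2\ge NA/2$ on $S$ outside a set of measure $O(N^{-1/2})$. Together with \eqref{eq:approx} this proves the proposition.
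\end{proof}

\begin{proof}[Proof of the remaining assertions of Theorem \ref{thm:main} and Corollary \ref{cor:square}]
Proposition \ref{prop:lower} shows that $\sqrt{\log N}$ is optimal. Combined with the Littlewood--Paley inequality, it shows that \eqref{eq:main} fails for $q=2$ and every $p\in(1,\infty)$. The estimate then also fails for $q<2$, since interpolation with the case $p=q=3$ would give a case with $q=2$. For $2<q\le p$, the same proposition shows that the constant in \eqref{eq:main} satisfies $CN^{1/2-1/q}\gtrsim_p\sqrt{\log N}$ for large $N$. Taking $\log N\simeq1/(q-2)$ gives $C\gtrsim_p(q-2)^{-1/2}$ as $q\downarrow2$.

For $q>p$ we use the argument of C.~Fefferman \cite{Fef71}. Given $\eps>0$, there are finitely many rectangles $R_j$ of length $1$, with long directions $v_j$, such that $|\bigcup_jR_j|\le\eps\sum_j|R_j|$ and the translates $R_j+2v_j$ are pairwise disjoint \cite[Section X.1]{Ste93}. Let $v=v_j$ on $R_j+2v_j$, and put $f_{k_j}(z):=\ind_{R_j}(z)e(2^{k_j}v_j^\perp\cdot z)$ for distinct integers $k_j$. Then $|H_{v_j}f_{k_j}|\gtrsim1$ on $R_j+2v_j$, and $\|P_{k_j}f_{k_j}-f_{k_j}\|_p\to0$ as $k_j\to\infty$. So for large $k_j$, \eqref{eq:main} and H\"older's inequality would give
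\[
 \sum_j|R_j|\lesssim C^p\int\Big(\sum_j\ind_{R_j}\Big)^{p/q}\le C^p\eps^{1-p/q}\sum_j|R_j|,
\]
which is false for small $\eps$.
\end{proof}

\end{document}
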